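\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem} \rm }{\end{rem}}
\newtheorem*{theo}{Theorem}

\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\WW}{\mathcal W}

\title{Uniqueness of multisections and bundles over $S^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A multisection cuts an $(n+1)$--manifold into $n$ pieces whose partial intersections are $1$--handlebodies and whose total intersection is a surface. Multisections are known to exist in every dimension. We prove that they are unique up to isotopy and stabilization, in the smooth and PL categories. This extends the theorems of Reidemeister--Singer and Gay--Kirby to all dimensions and answers a question of Ben Aribi, Courte, Golla and Moussard. It follows that the monodromy of a bundle over the circle can always be isotoped to preserve a multisection of the fiber, and to permute its pieces in any prescribed way.
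\medskip

\noindent
\textsc{2020 MSC Class:} 57R65, 57Q99, 57K50.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Every closed $3$--manifold has a Heegaard splitting, and by Reidemeister and Singer \cite{Rei,Singer} it has only one up to isotopy and stabilization. Gay and Kirby \cite{GK} established both facts for trisections of $4$--manifolds. Ben Aribi, Courte, Golla and Moussard \cite{BCGM} carried the definition over to all dimensions: a multisection of an $(n+1)$--manifold has $n$ pieces, any $k<n$ of which meet in a $1$--handlebody, while all of them meet in a surface. Existence was proved in dimension $5$ in \cite{BCGM}. Moussard \cite{Mou} proved it for surface bundles, and for the bundles over the circle whose monodromy preserves a multisection of the fiber. Courte, Moussard, Ren and Zhou \cite{CMRZ} then proved it for all closed manifolds, and Sadykov \cite{Sad} for PL manifolds with a prescribed decomposition of the boundary.

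The question of uniqueness is raised in \cite[Question~1.3]{BCGM} and taken up again in \cite{Mou,CMRZ}. To our knowledge, it was open in every dimension greater than $4$. We answer it positively.

\begin{theo}[Theorem~\ref{th:main}]
Any two multisections of a closed smooth or PL manifold of dimension at least $3$ become isotopic after stabilizations.
\end{theo}

The result also holds for manifolds with boundary, and orientability is not needed. It removes the hypothesis from Moussard's construction for bundles over the circle.

\begin{theo}[Theorem~\ref{th:monodromy}]
Given a bundle over $S^1$ with closed connected fiber of dimension at least $3$, every multisection of the fiber has a stabilization which the monodromy preserves up to isotopy. The induced permutation of the pieces can be prescribed.
\end{theo}

The proof of uniqueness is an induction on the dimension. We work with decompositions whose pieces are arbitrary, and we improve a piece by digging tunnels in it and giving them to other pieces. Such trades go back to Takens \cite{Tak} and Singhof \cite{Singhof}, and they underlie the existence proofs of \cite{Mou,CMRZ,Sad}. Like Sadykov, we treat the pieces from the largest to the smallest. Our first observation is that a suitable system of tunnels in a piece is the same thing as a multisection of that piece. By induction, it is therefore unique up to stabilization, unless the piece has top dimension (Sections~\ref{sec:digging} and~\ref{sec:reduction}). For a top-dimensional piece, we show that the removal of a handle is a well-defined operation, and we conclude as in the proofs of the Reidemeister--Singer theorem (Section~\ref{sec:handles}). We obtain no bound on the number of stabilizations.

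The decompositions called multisections by Rubinstein and Tillmann \cite{RT} and by Islambouli and Naylor \cite{IN} are different objects, and we do not consider them.

All manifolds are compact. The smooth and PL categories are treated together, except in Lemma~\ref{lem:shear} and Proposition~\ref{prop:Phi}, where each needs its own argument; see Remark~\ref{rem:smooth} about corners. Isotopies of the ambient manifold fix its boundary. When $Y$ has codimension $0$ in $X$, we write $X\setminus Y$ for the closure of the complement.

\section{Multisections and colorings}
\label{sec:defs}

For a non-empty finite set $I$, let $\Delta^I$ be the simplex with vertex set $I$. Its {\em sector} $\Delta^I_i$ consists of the points whose $i$--th barycentric coordinate is maximal. A {\em coloring} of a manifold $W$ by a finite set $C$ is a decomposition $W=\cup_{i\in C}W_i$ into closed, possibly empty, subsets, which is locally the product of a manifold with the interior of some $\Delta^I$, $I\subset C$, cut into its sectors. These are essentially the pre-multisections of \cite{CMRZ} and the fillings of \cite{Sad}.

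The {\em pieces} of a coloring are the manifolds $W_I=\cap_{i\in I}W_i$ for $I\neq\emptyset$. The boundary of $W_I$ is the union of $\partial_-W_I=W_I\cap\partial W$ and $\partial_+W_I=\cup_{j\notin I}W_{I\cup\{j\}}$, and the latter is colored by $C\setminus I$. A piece $W_I$ has a {\em product neighborhood} $W_I\times\Delta^I$ in $\cup_{i\in I}W_i$, in which the colors of $I$ are read on the second factor and the other colors on the first; see \cite[Lemma~2.4]{BCGM} and \cite{Sad}. As with collars, it is unique up to isotopy.

We set $D(I,k)=\Delta^I\times D^k$, colored through the first factor. The pieces of its boundary are balls, except the one indexed by $I$, which is $S^{k-1}$. We often use the isomorphism of colored balls
\begin{equation}\label{eq:join}
\Delta^{A\sqcup B}\cong\Delta^A\times[-1,1]\times\Delta^B,
\end{equation}
where the negative half is colored through $\Delta^A$ and the positive half through $\Delta^B$.

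\begin{remark}\label{rem:smooth}
In the smooth category, \eqref{eq:join} holds after rounding corners, including those of the frontier between the colors of $A$ and the colors of $B$. In the same way, for any partition $C=A\sqcup B$, a coloring amounts to a smooth hypersurface with a coloring by $A$ on one side and a coloring by $B$ on the other, the two being transverse along the hypersurface. Passing from one description to the other is canonical up to isotopy. All our cut-and-paste operations modify such a hypersurface, and we round its corners in product coordinates, as for handle attachments.
\end{remark}

A piece $W_I$ is {\em good} if it is obtained from $\partial_-W_I\times[0,1]$ by adding $0$--handles and $1$--handles. A {\em multisection} of an $(n+1)$--manifold $W$ is a coloring by a set $C$ of $n$ colors in which $W_I$ is good for all $I\neq C$. The piece $\Sigma=W_C$ is the {\em central surface}. Each component of a good piece of dimension at least $3$ has a non-empty connected $\partial_+$, and it follows by induction on $n$ that each component of $W$, or of a piece, contains exactly one component of $\Sigma$. Hence, for closed connected orientable manifolds, this is the definition of \cite{BCGM,Mou}. For manifolds with boundary, compare \cite[Section~4]{CMRZ}; the relative multisections of Dissler \cite{Dis} are a special case.

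Let $C=A\sqcup B$ with $A,B\neq\emptyset$. The sphere
$$S^{n+1}=\big(\partial D(A,2)\times D(B,2)\big)\cup\big(D(A,2)\times\partial D(B,2)\big)$$
has a genus--$1$ multisection, in which the first term is colored by $A$ and the second by $B$. A {\em stabilization of type $\{A,B\}$} of a coloring is its connected sum with this sphere at a point of $W_C$ \cite[Section~5]{BCGM}. It keeps good pieces good. Two colorings are {\em stably isotopic} if they are related by isotopies, stabilizations and their inverses. For a multisection of a connected manifold, $\Sigma$ is connected, so that stabilizations are determined by their types and commute, up to isotopy. Stably isotopic multisections thus have a common stabilization.

\begin{theorem}\label{th:main}
Let $n\geq2$ and let $W$ be a compact smooth or PL $(n+1)$--manifold. Any coloring of $\partial W$ by $\{1,\dots,n\}$ extends to a multisection of $W$, and any two such multisections are stably isotopic.
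\end{theorem}

Existence is due to \cite{CMRZ} for closed manifolds and to \cite{Sad} for PL manifolds with boundary. We include it because the induction uses it. A {\em diagram} of a multisection of a closed orientable manifold is the surface $\Sigma$ with a cut-system for each $3$--dimensional piece. By \cite[Theorem~3.2]{BCGM}, it determines the manifold in the PL category, and in the smooth category up to dimension $6$. We deduce the following.

\begin{corollary}
Two multisection diagrams represent the same closed connected orientable PL manifold if and only if they are related by homeomorphisms of the surface, handleslides, stabilizations and destabilizations. The same holds for smooth manifolds of dimension at most $6$.
\end{corollary}

We will use Cerf's theorem \cite{Cerf}, in the form given in \cite[Theorem~4.2.12]{GS}: two relative handle decompositions of a compact smooth manifold, ordered by index, are related by isotopies, handle slides, and births and deaths of cancelling pairs.

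For $n=2$, the two categories agree and Theorem~\ref{th:main} is the relative Reidemeister--Singer theorem. Indeed, the multisections are then obtained by taking an ordered handle decomposition of the cobordism from $\partial_-W_1$ to $\partial_-W_2$ and cutting it between the $1$--handles and the $2$--handles. The birth of a pair of indices $(1,2)$ is a stabilization, and the other births and the slides induce isotopies.

{\em Until the end of Section~\ref{sec:handles}, we fix $n\geq3$, the set $C=\{1,\dots,n\}$, an $(n+1)$--manifold $W$ and a coloring of $\partial W$, which all colorings of $W$ extend. We assume that Theorem~\ref{th:main} holds for fewer than $n$ colors.}

\section{Digging tunnels}
\label{sec:digging}

Let $c$ be a coloring of $W$ and let $\emptyset\neq B\subsetneq C$. A {\em patch} in $W_B$ is a codimension--$0$ submanifold $N\subset W_B$, disjoint from $\partial W$ and colored by $C\setminus B$, such that $\partial_0N=N\cap\partial W_B$ is a codimension--$0$ submanifold of $\partial_+W_B$ on which the two colorings agree. To {\em dig} $N$ is to recolor $N\times\Delta^B$ through its first factor. We denote the resulting coloring by $c[N]$. Its piece of index $B$ is $W_B\setminus N$. We set $\partial_0N_J=N_J\cap\partial_0N$, and we call $N$ a {\em tunnel} if every piece $N_J$ is obtained from $\partial_0N_J\times[0,1]$ by adding $0$--handles and $1$--handles.

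The following two changes affect $c[N]$ only by an isotopy, since they move the frontier between the colors of $B$ and the other colors across a collar on which both colorings are products:
\begin{itemize}
\item enlarging $N$ by a collar of part of $\partial_+(W_B\setminus N)$, with the product coloring;
\item replacing the factor $\Delta^B$ by a non-empty union of its sectors, see \eqref{eq:join}.
\end{itemize}

The next computation appears, for handles, in \cite[Section~3]{CMRZ} and \cite{Sad}.

\begin{lemma}\label{lem:pieces}
Let $N$ be a patch in $W_B$ and let $J\not\supset B$. Up to isotopy, digging $N$ leaves $W_J$ unchanged if $J\subset B$. Otherwise, it glues to $W_J$ the product of $N_{J\setminus B}$ with a ball, along the product of $\partial_0N_{J\setminus B}$ with that ball. In particular, if $N$ is a tunnel and $W_J$ is good, then $W_J$ remains good.
\end{lemma}
\begin{proof}
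Pick $b\in B\setminus J$ and dig with the single sector $\Delta^B_b$. Then $W_J$ loses nothing, and if $J\not\subset B$ it gains $N_{J\setminus B}\times\Delta^B_{(J\cap B)\cup\{b\}}$.
\end{proof}

Let $\emptyset\neq A\subset C\setminus B$. An {\em exchange of type $(A,k;B,l)$} is the digging of a patch $N=D(A,k)\times D^l$ with $\partial_0N=\partial D(A,k)\times D^l$. Counting dimensions gives
\begin{equation}\label{eq:dim}
|A|+|B|+k+l=n+3.
\end{equation}
The {\em box} $D(A,k)\times D(B,l)$ is colored through its second factor before the exchange, and through its first factor afterwards. Hence the inverse operation is an exchange of type $(B,l;A,k)$. For $j\in A$, one may also give the whole box the color $j$: the result is isotopic, because by \eqref{eq:join} the other colors occupy a collar of part of $\partial D(A,k)$.

When $k\leq1$, the patch is a tunnel and we call the exchange a {\em tubing in $W_B$}. A tubing of type $(\{j\},0;B,l)$ gives the color $j$ to a small ball around an interior point of $W_B$; we call it a {\em birth}. A stabilization of type $\{A,B\}$ is a tubing of type $(A,1;B,2)$: take a neighborhood $D(A,2)\subset\partial_+W_B$ of a point of $W_C$, push its equatorial disk $D(A,1)$ into $W_B$, and dig along it. Indeed, in the genus--$1$ sphere, the colors of $A$ fill a neighborhood of the unknotted sphere $\partial D(A,2)\times\{0\}$. One hemisphere alone gives the genus--$0$ multisection, and the other one is the pushed disk.

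\begin{lemma}\label{lem:compose}
{\rm(a)} The digging of a tunnel in $W_B$ is a sequence of isotopies and tubings in $W_B$.

{\rm(b)} A coloring obtained from $c$ by successively digging tunnels in pieces $W_{B'}$ with $B'\supset B$ is isotopic to $c[N]$ for some tunnel $N\subset W_B$.
\end{lemma}
\begin{proof}
(a) Let $N$ be the tunnel. Choose product neighborhoods of the pieces $N_J$ by decreasing $|J|$, each in the complement of the previous ones. This cuts $N$ into blocks $N_J^\circ\times\Delta^J$, where $N_J^\circ$ is a shrunken copy of $N_J$. Dig the blocks by increasing $|J|$. The block of $J$ is then attached along $(N_J^\circ\times\partial\Delta^J)\cup(\partial_0N_J^\circ\times\Delta^J)$. A collar of $\partial_0N_J^\circ$ contributes an isotopy, and a $k$--handle $D^k\times D^l$ of $N_J^\circ$ contributes the patch $D(J,k)\times D^l$, where $k\leq1$.

(b) The union of two successive tunnels in $W_B$ is a tunnel. It remains to treat one tunnel $N'\subset W_{B'}$, where $B'=B\sqcup E$ and $E\neq\emptyset$. First dig a collar $N^0$ of $\partial_+W_B$, away from $\partial W$; this is an isotopy. Then dig $N'$ with the sectors of the colors of $B$. By \eqref{eq:join}, this recolors $N'\times\Delta^E\times[0,1]\times\Delta^B$, so that we have dug the patch $N=N^0\cup(N'\times\Delta^E\times[0,1])$ of $W_B$. If $J\subset E$, the piece $N_J$ is the collar $N^0_J$. Otherwise, it is obtained from this collar by gluing the product of $N'_{J\setminus E}$ with a ball, along the product of $\partial_0N'_{J\setminus E}$ with that ball. Thus $N$ is a tunnel.
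\end{proof}

Color $\partial W_B$ by a new color $*$ near $\partial_-W_B$, and by $C\setminus B$ elsewhere. After adding a collar, a patch $N$ defines an extension of this coloring to $W_B$, in which $W_B\setminus N$ has color $*$. Up to isotopy, every extension arises in this way. For $J\subset C\setminus B$, its piece of index $J\cup\{*\}$ is, up to a collar, the piece of index $J\cup B$ of $c[N]$. There are $n-|B|+1$ colors, and $\dim W_B=n-|B|+2$. So {\em this coloring is a multisection of $W_B$ if and only if $N$ is a tunnel and the pieces of $c[N]$ of index $I$ are good for all $B\subset I\subsetneq C$.} We then say that the tunnel $N$ is {\em full}.

\begin{lemma}\label{lem:full}
Assume that $|B|\geq2$.
\begin{itemize}
\item[(a)] Full tunnels exist in $W_B$. If $N$ and $N'$ are full, then $c[N]$ and $c[N']$ become isotopic after stabilizations which are tubings in pieces $W_{B'}$ with $B'\supset B$.
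\item[(b)] If $N$ is a tunnel and $W_B\setminus N$ is good, then isotopies and tubings in pieces $W_{B'}$ with $B'\supsetneq B$ turn $c[N]$ into $c[N']$ for some full tunnel $N'$.
\item[(c)] Let $Q\subset W_B$ be a codimension--$0$ submanifold, disjoint from $\partial W$, whose frontier is transverse to the coloring of $\partial_+W_B$. There is a tunnel $N$, disjoint from $Q$, such that $W_B\setminus N$ is obtained from a regular neighborhood of $Q\sqcup\partial_-W_B$ by adding $0$--handles and $1$--handles.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Since $2\leq n-|B|+1<n$, Theorem~\ref{th:main} applies to $W_B$. An isotopy of a multisection of $W_B$ induces an isotopy of $c[N]$. A stabilization of type $\{A,E\cup\{*\}\}$, with $E$ possibly empty, is a tubing along a pushed disk in the piece of index $E\cup\{*\}$. Perform it with the sector of color $*$. As in the proof of Lemma~\ref{lem:compose}(b), its effect on $c[N]$ is the tubing along the same disk in the piece of index $E\cup B$. This is a stabilization of type $\{A,E\cup B\}$.

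(b) For each $j\notin B$ such that $B\cup\{j\}\neq C$, in turn, dig a full tunnel in $W_{B\cup\{j\}}$. By fullness and Lemma~\ref{lem:pieces}, all the $W_I$ with $B\subset I\subsetneq C$ are good at the end. Now apply Lemma~\ref{lem:compose}.

(c) Remove a regular neighborhood of $Q$ from $W_B$, give its frontier the color $*$, and extend the coloring of the boundary to a multisection.
\end{proof}

\section{Reducing to the top-dimensional pieces}
\label{sec:reduction}

A {\em weak multisection} is a coloring in which $W_1,\dots,W_n$ are good. A tubing in $W_B$ is {\em deep} if $|B|\geq2$. By Lemma~\ref{lem:pieces}, deep tubings preserve weak multisections. Let $\WW$ be the set of weak multisections of $W$ modulo isotopies and deep tubings.

\begin{proposition}\label{prop:reduction}
Every class in $\WW$ contains a multisection, and two multisections in the same class are stably isotopic.
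\end{proposition}
\begin{proof}
Let $\DD$ be a family of non-empty proper subsets of $C$ which contains the singletons and is closed under taking non-empty subsets. Call a coloring {\em $\DD$--good} if $W_I$ is good for all $I\in\DD$. The {\em $\DD$--moves} are the isotopies, the stabilizations, and the tubings in pieces $W_{B'}$ with $B'\notin\DD$. By Lemma~\ref{lem:pieces}, they preserve $\DD$--good colorings, on which they generate a relation that we call {\em $\DD$--equivalence}.

Let $B\neq C$ be minimal among the non-empty sets outside $\DD$, and set $\DD'=\DD\cup\{B\}$. For a $\DD$--good coloring $c$, choose a tunnel $N\subset W_B$ such that $W_B\setminus N$ is good. Then $c[N]$ is $\DD'$--good, and it is obtained from $c$ by isotopies and deep tubings. By Lemma~\ref{lem:full}(a,b), such a tunnel exists and the $\DD'$--equivalence class $F(c)$ of $c[N]$ does not depend on it. If $c$ is already $\DD'$--good, then $F(c)$ is the class of $c$, since we can take $N=\emptyset$.

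We claim that $F(c)=F(c')$ when $c'$ is obtained from $c$ by a $\DD$--move. This is clear for an isotopy, and for a tubing in $W_B$ it follows from Lemma~\ref{lem:compose}(b). Any other move is a $\DD'$--move, and it is supported in a ball which meets the piece $W_B$ of $c$ in a disjoint union of balls. For a stabilization, this is immediate. For a tubing of type $(A',k;B',l)$, take a regular neighborhood of the box. The box misses $W_B$ if $B\not\subset A'\cup B'$, and meets it in a ball if $B\subset B'$. In the remaining case, it meets $W_B$ in the product of a ball with a piece of $\partial D(A',k)$, and this piece is a ball or $S^{k-1}$, with $k\leq1$.

By Lemma~\ref{lem:full}(c), there is therefore a tunnel $N$ away from the support of the move such that $c[N]$ is $\DD'$--good. It is also a tunnel for $c'$, and the same $\DD'$--move takes $c[N]$ to $c'[N]$. Hence $c'[N]$ is $\DD'$--good, and $F(c)=F(c')$.

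It follows that two $\DD'$--good colorings which are $\DD$--equivalent are $\DD'$--equivalent. Start with the family of singletons and add the other proper subsets one at a time. At the end, the $\DD$--good colorings are the multisections, and the only $\DD$--moves are isotopies and stabilizations.
\end{proof}

\section{Removing handles from a top-dimensional piece}
\label{sec:handles}

It remains to show that $\WW$ is not empty and that all multisections have the same class in it. For this, we associate a class in $\WW$ to every coloring in which $W_2,\dots,W_n$ are good, by removing from $W_1$ its handles of index at least $2$.

Fix a codimension--$0$ submanifold $M\subset W$, and consider the colorings such that $W_1=M$ and $W_2,\dots,W_n$ are good. In the smooth category, we use Remark~\ref{rem:smooth} with $A=\{1\}$, so that $\partial_+M$ is smooth. An {\em $M$--isotopy} is an isotopy of $W$ which preserves $M$. A {\em standard ball} is a ball in the interior of $W$ which is disjoint from $\partial M$, or which $\partial M$ cuts into two standard half-balls. By Lemma~\ref{lem:pieces}, an exchange of type $(A,k;B,l)$ with $A,B\neq\{1\}$ only changes $W_1$ by an isotopy supported in a standard ball around the box. We always compose it with the inverse isotopy, so that $W_1=M$ still holds.

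Let $\CC(M)$ be the set of these colorings modulo $M$--isotopies and deep tubings with $A\neq\{1\}$. We write $[c]$ for the class of $c$. Two comments are in order.
\begin{itemize}
\item An automorphism of $(W,M)$ supported in a standard ball acts trivially on $\CC(M)$. Indeed, conjugating it by an $M$--isotopy, we can move its support to a region where only one color other than $1$ appears, and it then preserves the coloring. So the choice of local identifications never matters.
\item When $1\in B$ and $|B|\geq2$, we dig in $W_B$ without using the sector of color $1$. The isotopies in Lemmas~\ref{lem:compose} and~\ref{lem:full} are then $M$--isotopies.
\end{itemize}

\begin{lemma}\label{lem:hide}
An exchange of type $(A,k;B,l)$ with $|A|,|B|\geq2$ and $1\in A\cup B$ does not change the class in $\CC(M)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pieces}, such an exchange preserves each $W_i$ up to isotopy. We argue by induction on $k+l$. If $k\leq1$ or $l\leq1$, the exchange or its inverse is a deep tubing. Otherwise, \eqref{eq:dim} provides a color $j\notin A\cup B$. Let $c$ and $c'$ be the colorings before and after the exchange, and let $c''$ be obtained by giving the box the color $j$.

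Cut $D(A,k)$ along $D(A,k-1)$ into two half-balls $D_-$ and $D_+$. Starting from $c$, give $D_-\times D(B,l)$ the color $j$. This is a birth in $W_{A\cup B}$, performed with the sectors of $B$. By \eqref{eq:join}, the sphere $\partial D_+$ is now colored like $\partial D(A\cup\{j\},k-1)$. Giving $D_+\times D(B,l)$ the color $j$ is thus an exchange of type $(A\cup\{j\},k-1;B,l)$. By induction, $[c]=[c'']$. Symmetrically, $[c']=[c'']$.
\end{proof}

\begin{lemma}\label{lem:shear}
Let $c$ and $c'$ have the same pieces $W_1$ and $W_2$. If their restrictions to $O=W_3\cup\dots\cup W_n$ differ by an isotopy of $O$, which is fixed near $\partial W$ but may move the frontier of $O$, then $[c]=[c']$.
\end{lemma}
\begin{proof}
Let $L$ be the frontier of $O$, colored by $\{3,\dots,n\}$, and let $G=L\cap W_{12}$, a hypersurface of $L$. We may regard the coloring of $O$ as fixed and $G$ as moving. As long as $G$ stays transverse to the coloring of $L$, the motion corresponds to an $M$--isotopy. We claim that the motion reduces to such steps and to finitely many {\em saddles}. A saddle takes place in a ball $D(A,k)\times[-1,1]\times D(B,l)\subset L$ with coordinates $(u,s,v)$, colored as in \eqref{eq:join}, in which $G$ is the graph
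$$s=\theta(u,v)=|v|-|u|+t$$
and the time $t$ crosses $0$. Here $|\cdot|$ stands for any radial function, whose sublevel sets are smaller copies of the colored ball.

In the smooth category, make the motion generic. Transversality then fails at finitely many times, at one non-degenerate tangency of $G$ with the interior of one piece $L_K$. Take coordinates $(z,x)$ in $L_K\times\Delta^K$. By the Morse lemma, $G$ has equation $\sum_{i\in K}\lambda_ix_i=\|z_+\|^2-\|z_-\|^2+t$, where the functions $\lambda_i$ have sum $0$ and, by genericity, do not vanish at the point. Making them constant near the point does not affect $G\cap L_K$, nor transversality to the other pieces. Let $A$ and $B$ be the sets of indices with $\lambda_i<0$ and $\lambda_i>0$, and normalize so that $\sum_B\lambda_i=1$. Set
$$s=\max_Bx_i-\max_Ax_i,\qquad\alpha=\max_Ax_i-\sum_A|\lambda_i|x_i,\qquad\beta=\max_Bx_i-\sum_B\lambda_ix_i.$$
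The equation becomes $s=(\beta+\|z_+\|^2)-(\alpha+\|z_-\|^2)+t$, which is a saddle.

In the PL category, a homeomorphism isotopic to the identity is a product of homeomorphisms supported in arbitrarily small balls \cite{HZ}. Since local identifications do not matter, we may assume that $G$ moves by finitely many pushes across balls of $L$. Triangulate $O$ so that these balls and the unions $W_3\cup\dots\cup W_i$ are full subcomplexes. Send each vertex to the least of its colors, and pull back the sectors by the resulting simplicial map $O\to\Delta^{\{3,\dots,n\}}$. This replaces each $W_3\cup\dots\cup W_i$ by a derived neighborhood, and gives a coloring transverse to all subcomplexes. By uniqueness of regular neighborhoods \cite[Chapter~3]{RS}, it is isotopic to the original coloring by an isotopy preserving the initial position of $G$, and also by one preserving the final position. For the same reason, we may change the triangulation between two pushes.

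We can thus assume that each ball is crossed one simplex at a time. To see this, identify the ball with a simplex, so that $G$ goes from its lower boundary to its upper boundary in a generic direction. Subdivide until the simplices are the domains of linearity of a convex function \cite{AI}, and order them by the vertical slope of this function. Each step pushes $G$ across a simplex $\sigma*\tau$, from $\sigma*\partial\tau$ to $\partial\sigma*\tau$. If a vertex of $\sigma$ and a vertex of $\tau$ have the same color, the coloring of the simplex is a product in the direction of the edge joining them, and the step is an isotopy preserving the coloring. Otherwise $\sigma\cong D(A,k)$ and $\tau\cong D(B,l)$ with $A\cap B=\emptyset$, and the step is a saddle. This proves the claim.

Now consider a saddle, and let $r$ be a coordinate normal to $L$, negative in $O$. For each $(u,v)$, the $(s,r)$--plane is cut into four regions. In $\{r\leq0\}$, we see the color of $u$ for $s\leq0$ and that of $v$ for $s\geq0$. In $\{r\geq0\}$, we see, say, the color $1$ for $s\leq\theta$ and the color $2$ for $s\geq\theta$. So $2$ is adjacent to the color of $u$ when $\theta<0$, and $1$ is adjacent to the color of $v$ when $\theta>0$. Set $A^+=A\cup\{2\}$ and $B^+=B\cup\{1\}$. In suitable diagonal coordinates $(\xi,\eta)$ of the plane, the colors of $A^+$ therefore occupy the region
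$$|\eta|+|v|+t\leq|\xi|+|u|.$$
By \eqref{eq:join}, this region is colored through $(\xi,u)\in D(A^+,k)$, and its complement through $(\eta,v)\in D(B^+,l)$. As $t$ crosses $0$, we see an exchange of type $(B^+,l;A^+,k)$, and Lemma~\ref{lem:hide} applies.
\end{proof}

By a {\em handle} of $M$, we mean a subset $h=D\times D^l$ of $M$, disjoint from $\partial W$, where $D$ is a disk, $l\geq2$ and $h\cap\partial M=\partial D\times D^l$. Thus $M$ is obtained from $M\setminus h$ by attaching an $l$--handle with cocore $D$. Set $S=\partial D\times\{0\}$. A coloring $c$ is {\em adapted} to $h$ if its restriction to $\partial D\times D^l$ only depends on the first factor, and $S\cap W_{12}$ is a disjoint union of disks, possibly empty. The first condition can always be achieved by transversality, and we do so without comment. For an adapted $c$, let $c/h$ be obtained by giving $h$ the color $2$. This adds $0$--handles and $1$--handles to $W_2$, so that $c/h$ has a class in $\CC(M\setminus h)$.

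\begin{proposition}\label{prop:Psi}
There is a map $\Psi_h:\CC(M)\to\CC(M\setminus h)$ such that $\Psi_h[c]=[c/h]$ for every adapted coloring $c$.
\end{proposition}
\begin{proof}
We first show that $[c_0/h]=[c_1/h]$ for two adapted colorings $c_0$ and $c_1=g_1(c_0)$ related by an $M$--isotopy $g_t$, in three cases.

(i) {\em The hypersurface $\partial W_{12}$ of $\partial_+M$ stays transverse to $S$.} By isotopy extension, we may assume that $W_2$ is moved in the same way by an $M$--isotopy $g'_t$ which preserves $h$. Then $(g'_t)^{-1}g_t$ preserves $W_1$ and $W_2$. Hence $c_0/h$ and $(g'_1)^{-1}(c_1/h)$ differ by an isotopy of $O$, and Lemma~\ref{lem:shear} applies to $M\setminus h$.

(ii) {\em The isotopy pushes a finger of $W_{12}$ along an arc of $\partial_+M$ ending on $S$, and creates one more disk in $S\cap W_{12}$.} By Lemma~\ref{lem:shear}, we may assume that a single color $j\geq3$ of $O$ appears near the finger. Then $c_1/h$ is obtained from $c_0/h$ by a tubing of type $(\{2\},1;\{1,j\},n-1)$ along the arc.

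(iii) {\em The piece $W_{12}$ is good, and disjoint from $h$ in both colorings.} By (i), we may shrink $W_{12}$, all along the isotopy, to a thin neighborhood of the union of $\partial_-W_{12}$ and a graph. The sphere $S$ has codimension $l\geq2$ in $\partial_+M$. In general position, the graph thus crosses $S$ finitely many times, transversely and inside its edges. At each crossing, a disk of $S\cap W_{12}$ appears as in (ii), moves across a $1$--handle of $W_{12}$ as in (i), and disappears by the inverse of (ii). Between the crossings, (i) applies.

Now let $c$ be arbitrary. A {\em preparation} of $c$ is an adapted coloring $c_1$ with $W_{12}\cap h=\emptyset$, obtained from $c$ by digging a tunnel in $W_{12}$ and applying an $M$--isotopy. Preparations exist: after digging a full tunnel, $W_{12}$ is good and can be moved off $h$ by general position. The class $[c_1/h]$ does not depend on the preparation. Indeed, further tubings in the pieces $W_B$ with $B\supset\{1,2\}$ take place away from $h$, and so do not change it. By Lemmas~\ref{lem:compose} and~\ref{lem:full}(a), such tubings make the tunnels of two preparations full, and then make the two preparations $M$--isotopic. We conclude by (iii). Set $\Psi_h(c)=[c_1/h]$.

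Clearly $\Psi_h(c)$ is invariant under $M$--isotopies. Let $c'$ be obtained from $c$ by a deep tubing with $A\neq\{1\}$, supported in a standard ball $Q$. After an $M$--isotopy, $Q$ is disjoint from $h$. Apply Lemma~\ref{lem:full}(c) to $Q\cap W_{12}$, and dig the resulting tunnel in both $c$ and $c'$. The piece $W_{12}$ now lies in a regular neighborhood of the union of $Q$, $\partial W$ and a graph, so that an $M$--isotopy fixing $Q$ moves it off $h$. We obtain preparations of $c$ and $c'$ which differ by the given tubing, away from $h$. Hence $\Psi_h(c)=\Psi_h(c')$.

Finally, assume that $c$ is adapted. Apply Lemma~\ref{lem:full}(c) to $h\cap W_{12}$, which is a union of balls $\delta\times D^l$, where $\delta$ runs over the disks of $S\cap W_{12}$. Digging the resulting tunnel does not change $[c/h]$. Afterwards, these balls, slightly enlarged, are $0$--handles of the good piece $W_{12}$. Each $\delta$ is therefore parallel to $\partial W_{12}$, and it can be removed from $S\cap W_{12}$ by (i) and the inverse of (ii). This gives a preparation $c_1$ with $[c_1/h]=[c/h]$.
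\end{proof}

\begin{lemma}\label{lem:rules}
Let $h=D\times D^l$ be a handle of $M$.
\begin{itemize}
\item[(a)] If $h'$ is a handle of $M$ disjoint from $h$, then $\Psi_{h'}\Psi_h=\Psi_h\Psi_{h'}$.
\item[(b)] If a handle $h'$ of $M\setminus h$ forms a cancelling pair with $h$, then $\Psi_{h'}\Psi_h$ is induced by the isotopy which pushes $M$ across the half-ball $h\cup h'$.
\item[(c)] If $M$ is good, $l=2$ and $D$ is parallel to $\partial_+M$, then $M\setminus h$ is good and $\Psi_h$ preserves the class in $\WW$.
\item[(d)] If $c'$ is obtained from $c$ by a tubing in $W_1$ with box $h$, then $\Psi_h[c]=[c']$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Use a coloring in which $W_{12}$ is good and has been moved off $h\cup h'$.

(b) After a birth in $W_{12}$ if necessary, and an $M$--isotopy, the half-ball $h\cup h'$ meets $\partial M$ in the interior of some $W_{1j}$ with $j\geq3$. The coloring $c$ is then adapted to $h$. Also, $c/h$ is adapted to $h'$, because the boundary of the cocore of $h'$ meets $h$ in one disk. Up to the stated isotopy, $(c/h)/h'$ is obtained from $c$ by a birth of color $2$ in $W_{1j}$.

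(c) A thickening of the parallelism is a $1$--handle $h^1$ of $M\setminus h$, and $h\cup h^1$ is a half-ball. So $M\setminus h$ is good. Place this half-ball as in (b). Giving it the color $2$ is a birth in $W_{1j}$. Giving $h^1$ its color $1$ back is then a tubing of type $(\{1\},1;\{2,j\},n-1)$. Both tubings are deep, and the result is $c/h$.

(d) Let $(A,k;\{1\},l)$ be the type of the tubing, so that $D=D(A,k)$. The set $S\cap W_{12}$ is empty, a disk, or $S^{k-1}$ with $k\leq1$. Hence $c$ is adapted. If $2\in A$, we saw in Section~\ref{sec:digging} that $c'$ is isotopic to $c/h$, and this isotopy preserves $M\setminus h$. If $2\notin A$, cut $D^l$ into two half-balls $D^l_\pm$. Let $c''$ agree with $c'$ on $D\times D^l_+$ and with $c/h$ elsewhere. It is obtained from $c'$ by a birth of color $2$ in $W_{A\cup\{1\}}$. It is obtained from $c/h$ by digging the patch $D\times(D^l_+\cap\partial D^l)$ of $W_{12}$ with the sector of color $2$, which is a tubing of type $(A,k;\{1,2\},l-1)$. Neither operation moves $W_1$, so that $[c']=[c'']=[c/h]$.
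\end{proof}

\begin{proposition}\label{prop:Phi}
There are maps $\Phi_M:\CC(M)\to\WW$, invariant under the isotopies of $W$, such that:
\begin{itemize}
\item[(1)] if $M$ is good, then $\Phi_M[c]$ is the class of $c$;
\item[(2)] for every handle $h$ of $M$, we have $\Phi_M=\Phi_{M\setminus h}\circ\Psi_h$.
\end{itemize}
\end{proposition}
\begin{proof}
Remove handles $h_1,\dots,h_r$ successively from $M$ until what remains is good. Then $\Psi_{h_r}\cdots\Psi_{h_1}$ induces a map $\CC(M)\to\WW$. This map does not change if $h_i,\dots,h_r$ are moved by an isotopy of the manifold $M'=M\setminus(h_1\cup\dots\cup h_{i-1})$, because $M'$--isotopies act trivially on $\CC(M')$. In what follows, (a), (b) and (c) refer to Lemma~\ref{lem:rules}.

In the smooth category, take an ordered handle decomposition of $M$ relative to $\partial_-M$, and remove its handles of index at least $2$, starting from the top. We check that the map is invariant under the moves of Cerf's theorem. For isotopies and slides, this follows from the previous paragraph and (a). For the birth of a pair of indices $(l,l+1)$, it follows from (b) if $l\geq2$ and from (c) if $l=1$, and it is obvious if $l=0$. This defines $\Phi_M$, and (1) is immediate. For (2), add $h$ to a handle decomposition of $M\setminus h$ and reorder the handles, using isotopies and (a).

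In the PL category, we argue by subdivision, in the spirit of \cite{Singer}. Let $M^\flat$ be $M$ minus a collar of $\partial_-M$, let $Y=M^\flat\cap\partial_+M$, and let $K$ be a decomposition of $(M^\flat,Y)$ into PL cells. Push $M$ off $Y$. Then remove regular neighborhoods of the cells of dimension at most $n-1$ outside $Y$, each one after its faces. These are handles, and by (a) their order is irrelevant. What remains is good: it has a $0$--handle for each $(n+1)$--cell and a $1$--handle for each $n$--cell outside $Y$. We get a map $\Phi_K$. We make two observations about elementary expansions, the inverses of elementary collapses.
\begin{itemize}
\item[($\alpha$)] Suppose that a triangulated disk of dimension at most $n-1$ is built from its boundary by expansions followed by the addition of one simplex. By (b), removing its interior simplices amounts to removing the disk as a single handle, the later handles being carried along by an isotopy.
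\item[($\beta$)] Suppose that the cells of dimension at most $n-1$ of a subcomplex $P\supset Y$ have been removed, and that what remains is good. If $K$ is built from $P$ by expansions and additions of cells of dimension at least $n$, then the remaining removals do not change the class in $\WW$. Indeed, an expansion by cells of dimensions $p$ and $p+1$ is covered by (b) if $p<n-1$ and by (c) if $p=n-1$, and the other steps remove nothing.
\end{itemize}
A triangulated PL ball becomes shellable after enough derived subdivisions \cite{AB}, and a shellable ball is built from its boundary as in ($\alpha$) \cite{Ben}. Any two cell decompositions thus have a common simplicial subdivision $K'$ in which all their cells are built in this way. Let $K$ be one of them. Apply ($\alpha$) to its cells of dimension at most $n-1$. The isotopies can be chosen to preserve the cells of $K$, because $K$ is locally a product along the interior of each cell. Then apply ($\beta$) to the other cells. This gives $\Phi_{K'}=\Phi_K$, so that $\Phi_M=\Phi_K$ is well defined.

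If $M$ is good, then $M^\flat$ is built on $Y$ with handles of indices $n$ and $n+1$. Some triangulation of $M^\flat$ is therefore built from $P=Y$ as in ($\beta$), which proves (1). For (2), choose $K$ so that the cocore of $h$ is a full shellable subcomplex, and remove its simplices first. By ($\alpha$), this amounts to removing $h$. The remaining removals are those given by a cell decomposition of $(M\setminus h)^\flat$, namely the one formed by the truncated simplices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $c_0$ be the coloring which is a product on a collar of $\partial W$ and has color $1$ elsewhere. Its pieces $W_2,\dots,W_n$ are good. Let $M_0$ be its first piece and set $\omega=\Phi_{M_0}[c_0]\in\WW$. By Proposition~\ref{prop:reduction}, the class $\omega$ contains a multisection.

Let $c$ be any multisection. We may assume that it is a product on the collar. Outside the collar, the union of its pieces $W_2,\dots,W_n$ is a tunnel $N\subset M_0$, and $c=c_0[N]$. By Lemma~\ref{lem:compose}(a), $c$ is obtained from $c_0$ by isotopies and tubings in the first piece. By Lemma~\ref{lem:rules}(d) and Proposition~\ref{prop:Phi}(2), these do not change the value of $\Phi$. By Proposition~\ref{prop:Phi}(1), the class of $c$ in $\WW$ is thus $\omega$. All multisections lie in this class, and so they are stably isotopic by Proposition~\ref{prop:reduction}.
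\end{proof}

\section{Multisecting fiber bundles over the circle}
\label{sec:bundles}

Koenig \cite{Koe}, for $3$--dimensional fibers, and Moussard \cite{Mou}, for $4$--dimensional fibers, observed that uniqueness yields a multisection preserved by the monodromy. We can now run this argument in any dimension, and also control the permutation.

\begin{theorem}\label{th:monodromy}
Let $X$ be a closed connected manifold of dimension $n\geq3$, let $\varphi$ be an automorphism of $X$, and let $\sigma$ be a permutation of $\{1,\dots,n-1\}$. Every multisection of $X$ can be stabilized to a multisection $X=\cup_{i=1}^{n-1}X_i$ such that, after an isotopy of $\varphi$, we have $\varphi(X_i)=X_{\sigma(i)}$ for all $i$.
\end{theorem}
\begin{proof}
For a multisection $\MM$ of $X$ and a non-empty proper set $I$ of colors, let $g_I$ be the genus of the handlebody $X_I$. There are unique integers $m_A$ such that $g_I=\sum_{\emptyset\neq A\subset I}m_A$ for all $I$. A stabilization of type $\{A,B\}$ adds $1$ to $g_I$ when $I$ contains $A$ or $B$, and preserves the other genera. So it adds $1$ to $m_A$ and $m_B$, and changes no other of these integers.

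For $r$ large, let $\MM_r$ be the stabilization of $\MM$ such that $\min(m_A,m_B)=r$ for every type $\{A,B\}$. It is well defined up to isotopy, and the operation $\MM\mapsto\MM_r$ commutes with the automorphisms of $X$ and with the permutations of the colors. By Theorem~\ref{th:main}, for any two multisections $\MM'$ and $\MM''$, the multisections $\MM'_r$ and $\MM''_r$ are isotopic for all large $r$. Apply this to $\varphi(\MM)$ and to $\MM$ with its colors permuted by $\sigma$.
\end{proof}

The integers $m_A$ also show that no type of stabilization can be omitted from Theorem~\ref{th:main}.

Let $W$ be an orientable bundle over $S^1$ with fiber $X$ as above. When the monodromy permutes the pieces of a genus--$g$ multisection of $X$ by a permutation with $c$ cycles, Moussard \cite[Theorem~4.1]{Mou} constructs an explicit multisection of $W$, of genus $(c+n-1)g+1$. Taking for $\sigma$ a single cycle, we obtain the following.

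\begin{corollary}\label{cor:bundle}
Every multisection of $X$ has a stabilization, of genus $g$ say, from which Moussard's construction produces a multisection of $W$ of genus $ng+1$. Every multisection of $W$ is stably isotopic to this one.
\end{corollary}

Moussard asks whether genus $ng+1$ can be reached from any invariant multisection of genus $g$. Corollary~\ref{cor:bundle} gives this only after stabilizing the fiber, and so does not settle that question. An Euler characteristic count does show that no smaller value is possible in general.

\begin{proposition}
If a closed connected orientable $(n+1)$--manifold $W$ with Betti numbers $b_j$ has a multisection of genus $\gamma$, then $2\gamma\geq\sum_{j=1}^n\binom{n-1}{j-1}b_j$.
\end{proposition}
\begin{proof}
Set $U_I=\cup_{i\in I}W_i$ and $k=|I|$. If $0<k<n$, the blocks of Lemma~\ref{lem:compose}(a) give $U_I$ a handle decomposition with indices at most $k$, and its complement one with indices at most $n-k$. So $W$ is obtained from $U_I$ by adding handles of index greater than $k$, and
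$$(-1)^k\big(\chi(U_I)-1\big)\geq\sum_{j=1}^k(-1)^{k-j}b_j.$$
For $k=n$, the left-hand side equals the right-hand side minus $1$. By inclusion--exclusion, the left-hand sides add up, over all non-empty $I$, to $1-\chi(\Sigma)=2\gamma-1$. We conclude with the identity $\sum_{k\geq j}(-1)^{k-j}\binom nk=\binom{n-1}{j-1}$.
\end{proof}

The connected sum $X$ of $g$ copies of $S^1\times S^{n-1}$ has a multisection of genus $g$, and for $W=X\times S^1$ the proposition gives $\gamma\geq ng+1$. It also shows that two multisections of \cite{Mou} have minimal genus: the one of genus $2g+n-1$ on the product of a genus--$g$ surface with $S^{n-1}$, and the one of genus $7$ on $S^2\times S^2\times S^1$.

\end{document}
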